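# Isolated spectral bands and the sharp range of the robust Ten Martini theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix any irrational frequency. Suppose an analytic quasiperiodic Schrödinger operator is subcritical, in a strip of half-width greater than $h$, on a set of energies of positive measure. We show that an arbitrarily small perturbation of the potential in $C^\omega_h$ creates an isolated band in the spectrum. Together with a theorem of Ge, Jitomirskaya and You, this determines exactly when the Ten Martini theorem is robust: all potentials near $2\lambda\cos2\pi\theta$ in $C^\omega_h$ have Cantor spectrum if and only if $|\lambda|e^{2\pi h}>1$.

## 1. Introduction

Fix an irrational $\alpha$. For a real-analytic function $v$ on $\mathbb T=\mathbb R/\mathbb Z$, consider
$$(H_{v,\theta}u)_n=u_{n+1}+u_{n-1}+v(\theta+n\alpha)u_n,\qquad S_{E,v}=\begin{pmatrix}E-v&-1\\1&0\end{pmatrix}.$$
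The spectrum $\Sigma_v$ does not depend on $\theta$. Let $L(E,y)$ be the Lyapunov exponent of the cocycle $(\alpha,S_{E,v}(\cdot+iy))$. An energy $E\in\Sigma_v$ with $L(E,0)=0$ is *subcritical* if $L(E,y)=0$ for small $|y|$, and *critical* otherwise.

Let $C^\omega_h$ be the space of real potentials that are bounded and holomorphic on $|\operatorname{Im}\theta|<h$, with the supremum norm. We say that Cantor spectrum is **$h$-robust** at $v$ if $\Sigma_{\tilde v}$ is a Cantor set for all $\tilde v$ in a $C^\omega_h$-neighbourhood of $v$. An **isolated band** is a compact interval of positive length that is a relatively open subset of the spectrum.

### Previous results

- Avila and Jitomirskaya [AJ1] solved the Ten Martini Problem: $v_\lambda=2\lambda\cos2\pi\theta$ has Cantor spectrum for all $\lambda\ne0$ and all irrational $\alpha$.
- Where $L(E,0)>0$, Cantor spectrum was proved by Goldstein and Schlag [GS] for almost every $\alpha$, by Han, Schlag and Yang [HSY] for Diophantine $\alpha$, and by Ge, Jitomirskaya and You [GJY2] for all irrational $\alpha$.
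- Call $v$ *Type I* if, for each $E\in\Sigma_v$, the function $L(E,\cdot)$ has a first turning point $y_1(E)\ge0$, followed by slope $2\pi$. Ge, Jitomirskaya and You [GJY1] proved that Cantor spectrum is $h$-robust at a Type I potential $v\in C^\omega_h$ when $h>\sup_{\Sigma_v}y_1$. For $v_\lambda$, this condition is $|\lambda|e^{2\pi h}>1$.
- According to [GJY1, GJY2], Argentieri and Avila have announced examples of small analytic potentials whose spectra contain intervals. I know that work only through these reports, and I claim no priority for the existence of intervals as such.

On narrower strips the stability argument of [GJY1] does not apply. This leaves open whether Cantor spectrum itself is robust there, even for the almost Mathieu operator. We show that it is not.

### New results

**Theorem 1.** *Let $\alpha$ be irrational, $0<h<h_*$, $v\in C^\omega_{h_*}$, and let $I$ be an open interval. Suppose that*
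$$\{E\in I:\ L(E,y)=0\text{ for all }|y|<h_*\}\tag{1}$$
*has positive Lebesgue measure. Then $v$ is a limit in $C^\omega_h$ of potentials whose spectrum has an isolated band inside $I$.*

There is no arithmetic condition on $\alpha$ and no smallness condition on $v$. The loss of analyticity is arbitrarily small.

**Corollary 2.** *For every irrational $\alpha$, every $\lambda\ne0$ and every $h>0$, Cantor spectrum is $h$-robust at $2\lambda\cos2\pi\theta$ if and only if $|\lambda|e^{2\pi h}>1$.*

For general $v$, let $h_c(v)$ be the supremum of those $h$ for which $v\in C^\omega_h$ and some $E\in\Sigma_v$ satisfies $L(E,y)=0$ for all $|y|<h$. Put $h_c(v)=0$ if there is no such $h$. For Type I potentials, $h_c(v)=\sup_{\Sigma_v}y_1$.

**Corollary 3.** *Let $\alpha$ be irrational and let $v$ be analytic.*

*(a) Cantor spectrum is not $h$-robust at $v$ for any $0<h<h_c(v)$. In particular, the threshold of [GJY1] cannot be lowered for any Type I potential.*

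*(b) Suppose $v$ has no critical energies. Then Cantor spectrum is $h$-robust at $v$ for every $h$ with $v\in C^\omega_h$ if and only if $L(\cdot,0)>0$ on $\Sigma_v$.*

Theorem 1 and the non-robustness assertions are the new results. The robustness assertions come from [GJY1, GJY2]. The proof of Theorem 1 uses neither those papers nor the almost reducibility theorem.

### Method

Liu and Yuan [LY], following Puig [P] and Avila–Jitomirskaya [AJ2], open gaps in two stages. They first build conjugacies on a wide strip from truncated Bloch waves, using Lagrange interpolation and subexponential growth of transfer matrices. They then average at a resonant energy, as in Moser–Pöschel [MP]. A gap opens because the reduced cocycle is not $\pm\mathrm{Id}$.

We run this mechanism in reverse. In §3, the first stage gives a nearby potential whose cocycle *is* conjugate to the identity at one energy. In §§4–5, we average at that energy, open two gaps, and close all the gaps between them. The two open gaps keep the boundary of a complex energy disc away from all resonances. This lets us close infinitely many gaps with one application of the implicit function theorem, at any frequency.

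Three further ideas are borrowed:

- extending estimates from the real axis by convexity [A2];
- removing a large finite set of Fourier modes in one step [HY];
- realizing perturbations of a cocycle by perturbations of the potential [ABD].

## 2. Preliminaries

Write $e(x)=e^{2\pi ix}$, $\|x\|_{\mathbb T}=\operatorname{dist}(x,\mathbb Z)$, $f^+=f(\cdot+\alpha)$ and $[f]=\int_{\mathbb T}f$. Let $R_x$ be the rotation by $2\pi x$, and put
$$\sigma_0=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad \sigma_+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad \sigma_-=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad \sigma=\sigma_++\sigma_-.$$
For scalar, vector or matrix functions, $W_h$ is the space with norm $\|f\|_h=\sum_n|\hat f(n)|e^{2\pi h|n|}$. This norm is submultiplicative and dominates the supremum norm on the strip.

Throughout, $q$ tends to infinity along the continued fraction denominators of $\alpha$. Constants $C,c>0$ do not depend on $q$. We use four known facts.

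**(F1)** [AFK, Theorem 1.2 and Lemma 1.5]. Let $\mathcal P\subset\mathbb T$ have full measure. For almost every $E$ with $L(E,0)=0$, the fibered rotation number lies in $\mathcal P$, and there is an analytic $B_0:\mathbb T\to SL(2,\mathbb R)$ with $(B_0^+)^{-1}S_{E,v}B_0\in SO(2)$.

**(F2)** [F]. The iterates of a continuous $SL(2,\mathbb C)$ cocycle over an irrational rotation with zero Lyapunov exponent have norm $e^{o(n)}$, uniformly in the phase.

**(F3)** For $0<|j|<q$ one has $\|j\alpha\|_{\mathbb T}\ge1/(2q)$. If the smallest factor is omitted from $\prod_{j=0}^{q-1}|1-e(x+j\alpha)|$, the remaining product lies in $[q^{-C},q^C]$, uniformly in real $x$ [AJ1, Lemma 9.7].

**(F4)** [J]. A real $E$ lies outside $\Sigma_v$ if and only if $(\alpha,S_{E,v})$ is uniformly hyperbolic.

We also need a standard surjection lemma.

**Lemma 4.** *Let $\mathcal L$ be a bounded linear map between real Banach spaces. Suppose that for every $f$ there is $x$ with $\|x\|\le K\|f\|$ and $\|\mathcal Lx-f\|\le\|f\|/4$. Let $\mathcal F$ be $C^1$, with $\|D\mathcal F-\mathcal L\|\le1/(4K)$ on the ball $\|x\|\le2K\|\mathcal F(0)\|$. Then $\mathcal F$ has a zero in this ball.*

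*Proof.* Start from $x_0=0$. Obtain $x_{j+1}-x_j$ by applying the hypothesis to $f=-\mathcal F(x_j)$. Inductively the iterates stay in the ball and $\|\mathcal F(x_{j+1})\|\le\frac12\|\mathcal F(x_j)\|$. So they converge to a zero. ∎

## 3. Collapsing one gap

**Proposition 5.** *Under the hypotheses of Theorem 1, let $h<h_1<h_*$. There are $E_0\in I$ and real potentials $v_0$, arbitrarily close to $v$ in $W_{h_1}$, such that*
$$(B^+)^{-1}S_{E_0,v_0}B=\mathrm{Id}\tag{2}$$
*for some $B\in W_{h_1}$ that takes values in $SL(2,\mathbb R)$ on the real axis.*

*Proof.* Fix $h_1<h_2<h_3<h_*$. The set
$$\mathcal P=\Big\{\rho:\ \inf_{j\in\mathbb Z}(1+|j|)^2\|2\rho+j\alpha\|_{\mathbb T}>0\Big\}$$
has full measure and is invariant under translation by $\alpha$. Choose $E_0$ in the set (1) such that (F1) holds and $E_0-v\not\equiv0$. Put $A=S_{E_0,v}$.

Since $A$ is homotopic to a constant, $(B_0^+)^{-1}AB_0=R_\varphi$ with $\varphi:\mathbb T\to\mathbb R$ analytic. The mean $\rho=[\varphi]$ differs from the rotation number by an element of $\alpha\mathbb Z+\mathbb Z$, so $\rho\in\mathcal P$. Fix $r>0$ with $B_0,\varphi\in W_r$.

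*Step 1: an approximate Bloch wave on a thin strip.* Set
$$\psi=\sum_{0<|j|<q}\frac{\hat\varphi(j)e(j\theta)}{e(j\alpha)-1},\qquad U=e(\psi)B_0\binom1{-i}.$$
The function $\psi$ is real. By (F3) and dominated convergence, $\|\psi\|_r=o(q)$. Hence $U$ is bounded on $\mathbb R$, $\|U\|_r\le e^{o(q)}$, and $\det(U,\bar U)=2i$. Here $\bar U$ is the holomorphic extension of the complex conjugate. Moreover,
$$AU=e(\rho+\varphi_q)U^+,\qquad \varphi_q=\sum_{|j|\ge q}\hat\varphi(j)e(j\theta),\tag{3}$$
and $\varphi_q=O(e^{-2\pi rq})$ on $\mathbb R$.

*Step 2: passing to a wide strip.* Since $\|U\|_r\le e^{o(q)}$, there is a Fourier truncation $V$ of $U$, of degree $o(q)$, with $\sup_{\mathbb R}|V-U|\to0$. It satisfies $\|V\|_{h_3}\le e^{o(q)}$. By Cramer's rule,
$$V=fU+g\bar U,\qquad \|f\|_r+\|g\|_r\le e^{o(q)},\qquad [f]\to1.$$
Define $\mathcal KV=e(\rho)A^{-1}V^+$. By (3), for $0\le n\le2q$ and on the real axis,
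$$\mathcal K^nV=f(\cdot+n\alpha)U+e(2n\rho)g(\cdot+n\alpha)\bar U+O(e^{-cq}).\tag{4}$$

Let $J=\mathbb Z\cap(-q/2,q/2]$ and
$$p(z)=\prod_{j\in J\setminus\{0\}}\frac{z-e(j\alpha)}{1-e(j\alpha)}\ \prod_{j\in J}\frac{z-e(2\rho+j\alpha)}{1-e(2\rho+j\alpha)}.$$
Then $p(1)=1$ and $\deg p<2q$. By (F3) and $\rho\in\mathcal P$, we have $|p|\le q^C$ on the unit circle. The coefficients of $p$ therefore obey the same bound.

Put $\tilde U=p(\mathcal K)V/[f]$. In (4), the polynomial $p$ removes all Fourier modes of $f$ and $g$ in $J$, except the mean of $f$. The modes outside $J$ contribute at most $e^{-\pi rq+o(q)}$. Thus
$$\tilde U=U+O(e^{-cq})\quad\text{on }\mathbb R.$$
On the other hand, (F2) on the lines $\operatorname{Im}\theta=\pm h_3$ and the maximum principle give $|\tilde U|\le e^{o(q)}$ for $|\operatorname{Im}\theta|\le h_3$.

Define a holomorphic matrix $\tilde B$, real on $\mathbb R$, by $\tilde U=\tilde B\binom1{-i}$. The functions $\det\tilde B-1$ and $A\tilde B-\tilde B^+R_\rho$ are exponentially small on $\mathbb R$, and at most $e^{o(q)}$ on the strip of half-width $h_3$. By the three-lines theorem, they are exponentially small on the strip of half-width $h_2$.

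Divide $\tilde B$ by $\sqrt{\det\tilde B}$. Then $\tilde B^+R_\rho\tilde B^{-1}\to A$ in $W_{h_1}$. For each $q$, choose an integer $m$ with $m\alpha$ sufficiently close to $\rho$ modulo $1$, and put $B_1=\tilde BR_{m\theta}$. We obtain
$$B_1^+B_1^{-1}\longrightarrow A\quad\text{in }W_{h_1}.\tag{5}$$

*Step 3: returning to Schrödinger form.* Note that $S_{E_0,v+w}=A(\mathrm{Id}+w\sigma_-)$. For scalar $w$ and traceless $Y$ in $W_{h_1}$, consider
$$(w,Y)\longmapsto\log\big(A^{-1}e^{-Y^+}S_{E_0,v+w}\,e^Y\big).\tag{6}$$
Its derivative at zero is $w\sigma_--(\mathcal S-1)Y$, where $\mathcal SY=A^{-1}Y^+A$. We show that this derivative is onto the traceless functions.

Let $\mathcal M$ be the set of finite sums $\sum_jg_j\mathcal S^j\sigma_-$ with scalar $g_j\in W_{h_1}$. It is an $\mathcal S$-invariant module. It lies in the range of the derivative, because $g\,\mathcal S^j\sigma_-=\mathcal S^j(g(\cdot-j\alpha)\sigma_-)$. With $b=E_0-v$, direct computation gives
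$$\mathcal S^{-1}\sigma_-=-\sigma_+,\qquad \mathcal S\sigma_-=b\sigma_0-\sigma_++b^2\sigma_-,\qquad \mathcal S\sigma_0=-\sigma_0-2b\sigma_-.$$
So $\mathcal M$ contains $\sigma_\pm$ and $b(\cdot+j\alpha)\sigma_0$ for every $j\ge0$.

The function $b$ has finitely many zeros modulo $1$ in $|\operatorname{Im}\theta|\le h_1$. Since $\alpha$ is irrational, its translates have no common zero there. This closed strip is the maximal ideal space of $W_{h_1}$, so the translates generate the unit ideal. Hence $\sigma_0\in\mathcal M$, and the derivative is onto.

Taking real parts shows that the derivative is also onto between the real subspaces. Thus (6) is open at zero. By (5), there are real $w,Y\to0$ with $e^{-Y^+}S_{E_0,v+w}e^Y=B_1^+B_1^{-1}$. Take $v_0=v+w$ and $B=e^YB_1$. ∎

Theorem 1 follows from Proposition 5 and the next result, which is proved in §§4–5.

**Proposition 6.** *Suppose that (2) holds with real $v_0,B\in W_{h_1}$, $\det B=1$, and let $0<h<h_1$. Then there are real potentials $\tilde v\to v_0$ in $W_h$ whose spectra have isolated bands converging to $\{E_0\}$.*

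## 4. A model with two open gaps

### 4.1. Coordinates

Let $(b_1,b_2)$ be the first row of $B$. If $u=(E-E_0)-(\tilde v-v_0)$, then (2) gives
$$(B^+)^{-1}S_{E,\tilde v}B=\mathrm{Id}+uP=e^{uP},\qquad P=-B^{-1}\sigma_-B=\begin{pmatrix}b_1b_2&b_2^2\\-b_1^2&-b_1b_2\end{pmatrix}.\tag{7}$$
By (2), the second row of $B^+$ is $(b_1,b_2)$. Since $\det B=1$, the functions $b_1,b_2$ are linearly independent. This has two consequences.

First, $\det[P]=[b_1^2][b_2^2]-[b_1b_2]^2>0$. Second, $b_1^2,b_1b_2,b_2^2$ are linearly independent, because a binary quadratic form factors over $\mathbb C$ and the $b_i$ are analytic. Hence the Fourier coefficients of $P$ span $\mathfrak{sl}(2,\mathbb C)$.

We make a constant change of basis that takes $SL(2,\mathbb R)$ to $SU(1,1)$ and diagonalizes $[P]$, and keep the names $B,P$. There are then a real $\kappa\ne0$ and trigonometric polynomials $d_\nu$ with
$$\kappa[P]=\pi i\sigma_0,\qquad [d_\nu P]=\sigma_\nu\quad(\nu=0,\pm).\tag{8}$$
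In formulas, $\nu=\pm$ stands for $\pm1$.

Our functions will also depend on a parameter $\tau$ in a closed disc $\Omega\subset\{|\tau|\le3\}$ with real centre. Let $W_h(\Omega)$ be the Banach algebra with norm
$$\|f\|_h=\sum_n\sup_{\tau\in\Omega}|\hat f(\tau,n)|\,e^{2\pi h|n|},$$
where the coefficients are continuous on $\Omega$ and holomorphic inside.

Put $f^*(\tau,\theta)=\overline{f(\bar\tau,\bar\theta)}$ for scalars and $f^*(\tau,\theta)=\sigma\overline{f(\bar\tau,\bar\theta)}\sigma$ for matrices. From now on, *real* means $f=f^*$. A real matrix function of determinant one takes values in $SU(1,1)$ at real arguments.

The maps to which we apply Lemma 4 commute with $*$. It therefore suffices to solve their linearized equations over $\mathbb C$ and to replace a solution $x$ by $(x+x^*)/2$.

### 4.2. Scales

Put $\eta=h_1-h$ and fix $D>10\pi h_1/\eta$. By Dirichlet's theorem, there is an integer $1\le k\le q/D$ with $\|k\alpha\|_{\mathbb T}\le D/q$. Let $a$ be the representative of $k\alpha$ modulo $1$ of least absolute value. Set
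$$\varepsilon=e^{-\eta q},\qquad \Lambda=e^{2\pi h_1k}.$$
Then
$$\frac1{2q}\le|a|\le\frac Dq,\qquad \Lambda\le\varepsilon^{-1/5}.\tag{9}$$
Define $\xi_n\in\mathbb R$ by $a\xi_n\equiv n\alpha\pmod 1$ and $|a\xi_n|\le\frac12$. By (F3),
$$|\xi_n-\xi_m|\ge\frac1{2D}\qquad\text{if }0<|n-m|<q.\tag{10}$$
Also $\xi_{-n}=-\xi_n$. For large $q$, we have $\xi_{n\pm k}=\xi_n\pm1$ whenever $|\xi_n|\le4$.

### 4.3. The free linear equation

Define
$$\mathcal T_0Y=a^{-1}\big(e^{-\pi ia\tau\sigma_0}Y^+e^{\pi ia\tau\sigma_0}-Y\big).$$
In the next two lemmas the norm is that of either $W_h(\Omega)$ or $W_{h_1}(\Omega)$.

**Lemma 7.** *Let $f=g(\tau)e(n\theta)\sigma_\nu$, and suppose $|\xi_n-\nu\tau|\ge d>0$ on $\partial\Omega$. Put $X=g(\nu\xi_n)\sigma_\nu$ if $\nu\ne0$ and $\nu\xi_n\in\Omega$, and $X=0$ otherwise. Then $f-e(n\theta)X=\mathcal T_0Y$ with $\|Y\|\le C\|f\|/d$.*

*Proof.* On this mode, $\mathcal T_0$ is multiplication by $a^{-1}\big(e(a(\xi_n-\nu\tau))-1\big)$. Since $|a(\xi_n-\nu\tau)|\le3/4$, this equals $\xi_n-\nu\tau$ times a holomorphic function of modulus at least $c$. Divide and apply the maximum principle. ∎

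**Lemma 8.** *(a) Fix a traceless $G\in W_{h_1}$ with $[G]=0$. Let $g(\tau,\theta)$ be scalar, with Fourier support in $\{n:|\xi_n|\le4\}$. Then there is $Y$ with $\|Y\|\le C\|g\|$ and $\|gG-\mathcal T_0Y\|\le o(1)\|g\|$.*

*(b) Let $X(\theta)$ be traceless and independent of $\tau$, with Fourier support in the same set. Then there are $Y$ and a scalar $w(\theta)$ with*
$$\|w\|+\|Y\|\le C\|X\|,\qquad \|wP-\mathcal T_0Y-X\|\le o(1)\|X\|.$$

*The terms $o(1)$ are uniform in $g$ and $X$.*

*Proof.* Choose $m_q\to\infty$ such that $\|j\alpha\|_{\mathbb T}>8|a|$ for $0<|j|\le m_q$. Let $G_q$ be the truncation of $G$ to these modes, so that $\|G-G_q\|\to0$. Every mode of $gG_q$ has $|\xi_n|>4$. Lemma 7 applies to each of them with $d=1$ and $X=0$, which proves (a).

For (b), write $X=\sum_\nu g_\nu\sigma_\nu$ and put $w=\sum_\nu g_\nu d_\nu$. Apply (a) to $G=d_\nu P-\sigma_\nu$. ∎

### 4.4. The model

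Let $\Phi(\tau;x,x')$ be the propagator from $x'$ to $x$ of the $1$-periodic differential equation $\partial_x\Phi=\Theta\Phi$, where
$$\Theta(\tau,x)=\pi i\tau\sigma_0+\pi\varepsilon\big(1-\tau+\tau e(x)\big)\sigma_++\pi\varepsilon\big(1-\tau+\tau e(-x)\big)\sigma_-.$$
Define
$$N(\tau,\theta)=\Phi(\tau;k\theta+a,k\theta),\qquad M(\tau,\theta)=\Phi(\tau;k\theta+1,k\theta),\qquad Q=M-\tfrac12(\operatorname{tr}M)\,\mathrm{Id}.$$
These functions are real, and $\operatorname{tr}M$ does not depend on $\theta$. Since $k\alpha\equiv a$, we have $NM=M^+N$. Hence
$$NQ=Q^+N.\tag{11}$$

Put $\ell(\tau)=\tau\sigma_0-i\varepsilon\sigma$, so that $\ell^2=(\tau^2-\varepsilon^2)\,\mathrm{Id}$. For real $t$, in $W_{h_1}(\{|\tau|\le3\})$,
$$\Theta(\tau,k\theta+t)=\pi i\ell+\tau\,O(\varepsilon\Lambda).$$
Duhamel's formula in this algebra gives
$$N^{\pm1}=e^{\pm\pi ia\ell}+\tau\,O(|a|\varepsilon\Lambda),\qquad M=e^{\pi i\ell}+\tau\,O(\varepsilon\Lambda).\tag{12}$$
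In particular, the operator
$$\mathcal TY=a^{-1}(N^{-1}Y^+N-Y)$$
satisfies $\|\mathcal T-\mathcal T_0\|\le C\varepsilon\Lambda$.

For the rest of §4 we work in $W_h(\Omega_0)$, where
$$\Omega_0=\{|\tau-\tfrac12|\le\tfrac12\}.$$
On this disc, $|\tau|\le|\tau+\varepsilon|$ and $\varepsilon\le|\tau+\varepsilon|$. The traceless part of $e^{\pi i\ell}$ is $i\frac{\sin\pi\tau}{\tau}\ell+O(\varepsilon^2)$. The function $\chi(\tau)=\tau(1-\tau)/(i\sin\pi\tau)$ is holomorphic near $\Omega_0$, and (12) yields
$$\chi Q=(1-\tau)\ell+(\tau+\varepsilon)\,O(\varepsilon\Lambda).\tag{13}$$

The model has a symmetry exchanging $\tau=0$ and $\tau=1$. For $\Gamma(x)=e^{\pi ix\sigma_0}\sigma$, one checks that
$$\Theta(\tau,x)=\Gamma'\Gamma^{-1}+\Gamma\,\Theta(1-\tau,x)\,\Gamma^{-1},\qquad \Gamma^2=\mathrm{Id},\qquad \Gamma(x+1)=-\Gamma(x).$$
Define the involution $(\mathcal Jf)(\tau,\theta)=\Gamma(k\theta)f(1-\tau,\theta)\Gamma(k\theta)^{-1}$. It satisfies
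$$\mathcal J\mathcal T=\mathcal T\mathcal J,\qquad \mathcal JQ=-Q,\qquad \mathcal J\sigma_0=-\sigma_0,\qquad \mathcal J\sigma_\pm=e(\mp k\theta)\sigma_\mp.\tag{14}$$
In particular, $\|\mathcal J\|\le C\Lambda$.

### 4.5. The linear equation at the model

Call a traceless function $f$ **$m$-removable** if
$$f=\mathcal TY+\phi Q+f',\qquad \|Y\|+\|\phi\|\le Cm/\varepsilon,\qquad \|f'\|\le Cm\,\varepsilon\Lambda,$$
with $Y$ traceless and $\phi$ scalar. Two rules follow from (13) and (14).

- **(R1)** If $\|(\tau+\varepsilon)\phi\|\le Cm$, then $\phi\,(1-\tau)\ell$ is $m$-removable.
- **(R2)** If $f$ is $m$-removable, then $\mathcal Jf$ is $\Lambda m$-removable.

For $|\xi_n|\le\frac14$, put $t_n=\sqrt{\xi_n^2+\varepsilon^2}\in[\varepsilon,\frac13]$. Opening the gap at $\tau=0$ moves the resonance from $|\xi_n|$ to $t_n$, which stays away from $\partial\Omega_0$.

**Lemma 9.** *Let $|\xi_n|\le\frac14$, and let $f=e(n\theta)f_0(\tau)$ be traceless with $f_0(t_n)=0$. Then $(1-\tau)f$ is $\|f\|$-removable. If $f_0$ is off-diagonal, then $f$ itself is $\|f\|$-removable.*

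*Proof.* Write $\xi=\xi_n$ and $t=t_n$. The function $g=f_0/(t^2-\tau^2)$ is holomorphic in $\Omega_0$. On $\partial\Omega_0$ we have $|\tau|^2=\operatorname{Re}\tau$, so
$$|\tau\pm t|^2=(1\pm2t)\operatorname{Re}\tau+t^2.$$
Thus $|\tau+t|\le3|\tau-t|$ on the boundary. By the maximum principle,
$$|g(\tau)|\le3|\tau+t|^{-2}\sup|f_0|\quad\text{on }\Omega_0.\tag{15}$$
Also, each of $|\xi|$, $\varepsilon$, $|\tau|$ and $|\tau+\varepsilon|$ is at most $|\tau+t|$ on $\Omega_0$.

Let $\mathcal Ag=\frac12(\ell g-g\ell)$. For traceless matrices, $\ell g+g\ell=\operatorname{tr}(\ell g)\,\mathrm{Id}$. This gives $\mathcal A^2g=(\tau^2-\varepsilon^2)g-\frac12\operatorname{tr}(\ell g)\ell$, and hence
$$f_0=(\xi-\mathcal A)(\xi+\mathcal A)g-\tfrac12\operatorname{tr}(\ell g)\,\ell.\tag{16}$$

Define $\mathcal T_\ell$ like $\mathcal T$, with $e^{\pi ia\ell}$ in place of $N$. On the $n$th mode it acts as
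$$a^{-1}\big(e^{2\pi ia(\xi-\mathcal A)}-1\big)=(\xi-\mathcal A)\,\mathcal E,\qquad \mathcal E=2\pi i+O(a).$$
Put
$$Y=e(n\theta)\,\mathcal E^{-1}(\xi+\mathcal A)g,\qquad \phi=-\tfrac12e(n\theta)\operatorname{tr}(\ell g).$$
By (16) and (15),
$$f=\mathcal T_\ell Y+\phi\ell,\qquad \|(\tau+\varepsilon)Y\|+\|(\tau+\varepsilon)\phi\|\le C\|f\|.$$
By (12), $\|(\mathcal T-\mathcal T_\ell)Y\|\le C\varepsilon\Lambda\|\tau Y\|\le C\varepsilon\Lambda\|f\|$. Multiplying by $1-\tau$ and using (R1) proves the first assertion.

If $f_0$ is off-diagonal, then $\operatorname{tr}(\ell g)=-i\varepsilon\operatorname{tr}(\sigma g)$. So (15) gives $\|\tau\phi\ell\|\le C\varepsilon\|f\|$. Write $\phi\ell=\phi\,(1-\tau)\ell+\tau\phi\ell$ and use (R1) again. ∎

**Lemma 10.** *Let $f=g(\tau)e(n\theta)\sigma_\nu$. There is a constant traceless matrix $X$ with $|X|\le C\sup|g|$ such that $f-e(n\theta)X$ is $\Lambda^2\|f\|$-removable. Moreover, $X=0$ if $|\xi_n|>2$.*

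*Proof.* There are four cases.

*Case 1: $\nu\ne0$ and $|\xi_n|\le\frac14$.* Take $X=g(t_n)\sigma_\nu$ and apply Lemma 9.

*Case 2: $\nu\ne0$ and $|\nu\xi_n-1|\le\frac14$.* Put $n'=n-\nu k$, so that $|\xi_{n'}|\le\frac14$. Take $X=g(1-t_{n'})\sigma_\nu$. By (14),
$$\mathcal J\big(f-e(n\theta)X\big)=\big(g(1-\tau)-g(1-t_{n'})\big)\,e(n'\theta)\,\sigma_{-\nu}.$$
This function has norm at most $2\Lambda\|f\|$. Apply Lemma 9 and then (R2).

*Case 3: $\nu=0$ and $|\xi_n|\le\frac14$.* Put $t=t_n$ and $p(\tau)=\tau(1-\tau)/(\tau+t)$. Then $|p|\le1$ on $\Omega_0$, and
$$p(t)-p(1-t)=(1-t)(\tfrac12-t)\ge\tfrac19.$$
So we can write $g=c_0+c_1p+\tilde g$, where $\tilde g(t)=\tilde g(1-t)=0$ and $|c_0|+|c_1|+\sup|\tilde g|\le C\sup|g|$. We treat the three terms separately.

The constant $c_0\sigma_0$ is put into $X$.

For the second term, use
$$p\,\sigma_0=\frac{(1-\tau)\ell}{\tau+t}+\frac{i\varepsilon(1-\tau)}{\tau+t}\,\sigma.$$
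Rule (R1) handles the first summand. The second is bounded and off-diagonal, so Case 1 handles it.

For the third term, let $\tilde f=\tilde g\,e(n\theta)\sigma_0$. Lemma 9 applies to both $\tilde f$ and $\mathcal J\tilde f$. Since
$$\tilde f=(1-\tau)\tilde f+\mathcal J\big((1-\tau)\mathcal J\tilde f\big),$$
rule (R2) finishes this case.

*Case 4: all other modes.* Here $|\xi_n-\nu\tau|\ge\frac14$ on $\partial\Omega_0$. Use Lemma 7 and $\|\mathcal T-\mathcal T_0\|\le C\varepsilon\Lambda$. ∎

Sum Lemma 10 over $n$ and $\nu$, and apply Lemma 8(b) to the resulting function $X(\theta)$. Since $\varepsilon\Lambda^3\to0$ and $\Lambda^2/\varepsilon\le\varepsilon^{-7/5}$, we obtain the main linear estimate. It involves no loss of domain in either variable.

**Lemma 11.** *For every traceless $f\in W_h(\Omega_0)$ there are a scalar $w(\theta)$, a traceless $Y(\tau,\theta)$ and a scalar $\phi(\tau,\theta)$ such that, uniformly in $f$,*
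$$\|wP-\mathcal TY-\phi Q-f\|\le o(1)\|f\|,\qquad \|w\|\le C\|f\|,\qquad \|Y\|+\|\phi\|\le C\varepsilon^{-7/5}\|f\|.$$

## 5. Proof of Proposition 6

### Step 1: averaging

For $Y,Z$ of bounded norm,
$$e^{-Y-aZ}e^{Y}=\mathrm{Id}-a\int_0^1e^{-tY}Ze^{tY}\,dt+O(a^2).\tag{17}$$
With $m_q$ as in the proof of Lemma 8, put
$$Y_0=a\kappa\tau\sum_{0<|j|\le m_q}\frac{\hat P(j)e(j\theta)}{e(j\alpha)-1}.$$
This function is real, and $\|Y_0\|_{h_1}\to0$ by dominated convergence. Also $(Y_0^+-Y_0)/a=\kappa\tau(P-[P])+o(1)$. So (8) and (17) give, uniformly for scalar $u$ of bounded norm,
$$e^{-Y_0^+}e^{a(\kappa\tau+u)P}e^{Y_0}=\mathrm{Id}+a\big(\pi i\tau\sigma_0+uP+o(1)\big).\tag{18}$$

### Step 2: reaching the model up to an error $O(\varepsilon^3)$

By (10), there is $\varrho\in[2,3]$ at distance at least $1/(4D)$ from the symmetric set $\{\xi_n:|n|<q/2\}$. In this step we work in $W_{h_1}(\Omega_1)$, where $\Omega_1=\{|\tau|\le\varrho\}$. Let $\Pi$ be the projection onto the modes $|n|<q/2$.

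The unknowns are scalars $w(\theta)$ and $s(\tau)$, and a traceless $Y(\tau,\theta)$. Put $Z=(Y^+-Y)/a$, and give $x=(w,s,Y)$ the norm $\|w\|+\|s\|+\|Y\|+\|Z\|$. Define
$$\mathcal F_1(x)=a^{-1}\log\Big(N^{-1}e^{-Y^+}e^{-Y_0^+}e^{a(\kappa\tau+s+w)P}e^{Y_0}e^Y\Big).$$
By (12), (17) and (18), this map is holomorphic on the unit ball, and uniformly there
$$\mathcal F_1(x)=-\pi i\tau\sigma_0-\int_0^1e^{-tY}Ze^{tY}dt+e^{-Y}\big(\pi i\tau\sigma_0+(s+w)P\big)e^Y+o(1).$$
In particular, $\mathcal F_1$ is uniformly bounded and $\mathcal F_1(0)=o(1)$. Since
$$\mathcal T_0Y=Z-\pi i\tau(\sigma_0Y-Y\sigma_0)+O(|a|\,\|x\|),$$
Cauchy's estimates give, for $\|x\|\le\frac12$,
$$\|D\mathcal F_1(x)-\mathcal L_1\|\le o(1)+C\|x\|,\qquad \mathcal L_1x=(s+w)P-\mathcal T_0Y.$$

We now check the solvability hypothesis of Lemma 4 for $\Pi\mathcal L_1$. Let $f=\Pi f$ be traceless.

- By (8), the diagonal part of $[f]$ equals $s(\tau)[P]$ for some $s$. By Lemma 8(a), it has the form $sP-\mathcal T_0Y$, up to an error of norm $o(1)\|f\|$.
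- Lemma 7 applies to every other component of $f$ with $d=1/(4D)$. Lemma 8(b) handles the constant matrices that remain.

Thus $\|\mathcal L_1x-f\|\le o(1)\|f\|$, with $\|w\|+\|s\|+\|Y\|\le C\|f\|$. Also $\|Z\|\le C(\|\mathcal T_0Y\|+\|Y\|)\le C\|f\|$.

Lemma 4, with $K$ independent of $q$, gives a real zero $(w_1,s,Y_1)=o(1)$ of $\Pi\mathcal F_1$. The remainder $F=\mathcal F_1(w_1,s,Y_1)$ is bounded in $W_{h_1}(\Omega_1)$ and has only modes $|n|\ge q/2$. Therefore
$$\|F\|_h\le Ce^{-\pi\eta q}\le C\varepsilon^3.\tag{19}$$

Put $\Psi_1=e^{Y_0}e^{Y_1}$ and $P_1=\Psi_1^{-1}P\Psi_1=P+o(1)$. For every scalar $w$,
$$(\Psi_1^+)^{-1}e^{a(\kappa\tau+s+w_1+w)P}\,\Psi_1=Ne^{aF}e^{awP_1}.\tag{20}$$

### Step 3: removing the error

Restrict to $W_h(\Omega_0)$. For $x=(w,Y,\phi)$, with $w$ independent of $\tau$ and with norm $\|w\|+\|Y\|+\|\phi\|$, define
$$\mathcal F_2(x)=a^{-1}\log\Big(e^{-a\phi Q}N^{-1}e^{-Y^+}Ne^{aF}e^{awP_1}e^Y\Big).$$
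Then $\mathcal F_2(0)=F$. As a function of $(x,F)$, this expression is holomorphic on a ball of fixed radius, and it is bounded there by $C/|a|\le Cq$. Cauchy's estimates give
$$\|D\mathcal F_2(x)-\mathcal L_2\|\le Cq(\|x\|+\|F\|),\qquad \mathcal L_2x=wP_1-\mathcal TY-\phi Q.$$

In Lemma 11, the bound on $w$ does not depend on $q$. So that lemma remains true with $P_1$ in place of $P$. Hence $\mathcal L_2$ satisfies the hypothesis of Lemma 4 with $K=C\varepsilon^{-7/5}$. By (19),
$$qK^2\|F\|\le Cq\,\varepsilon^{1/5}\longrightarrow0.$$
Lemma 4 therefore gives a real zero $(w_2,Y_2,\phi)=o(1)$ of $\mathcal F_2$.

Define
$$\tilde v=v_0-a(w_1+w_2),\qquad E(\tau)=E_0+a\big(\kappa\tau+s(\tau)\big),\qquad \Psi=B\Psi_1e^{Y_2}.$$
The potential $\tilde v$ is real and independent of $\tau$, and $\|\tilde v-v_0\|_h=o(|a|)$. Since $s=o(1)$ on $|\tau|\le2$, the function $E$ is real and strictly monotone on $[0,1]$. By (7) and (20), we have the exact identity
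$$(\Psi^+)^{-1}S_{E(\tau),\tilde v}\,\Psi=\tilde N,\qquad \tilde N:=Ne^{a\phi Q},\qquad \tau\in[0,1].\tag{21}$$
By (11), $\tilde NQ=Q^+\tilde N$.

### Step 4: the spectrum

Put $\Delta(\tau)=\det Q=1-\frac14(\operatorname{tr}M)^2$. This function is real on the real axis. By (12) and (14),
$$\Delta(\tau)=\sin^2\pi\tau+o(1)\ \text{ on }|\tau|\le3,\qquad \Delta(1-\tau)=\Delta(\tau).$$
At $\tau=0$ we have $M=e^{\pi\varepsilon\sigma}$, so $\Delta(0)=-\sinh^2\pi\varepsilon<0$.

By Rouché's theorem, $\Delta$ has exactly two zeros in $|\tau|<\frac14$. Since $\Delta(\pm\frac14)>0$, one of them is negative and the other, $\tau_0$, is positive. Hence $\Delta>0$ on $(\tau_0,1-\tau_0)$, and $\Delta<0$ on $[0,\tau_0)\cup(1-\tau_0,1]$.

*Suppose $\Delta(\tau)>0$.* For real $\theta$, the matrix $i\sigma_0Q$ is Hermitian with determinant $\Delta$, so it is definite. Since $\tilde N\in SU(1,1)$ and $\tilde NQ=Q^+\tilde N$,
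$$\tilde N^\dagger(i\sigma_0Q^+)\tilde N=i\sigma_0Q.$$
Thus the cocycle preserves a continuous family of norms, and its iterates are bounded. By (21) and (F4), $E(\tau)\in\Sigma_{\tilde v}$.

*Suppose $\Delta(\tau)<0$.* Then $M$ has eigenvalues $\iota e^{\pm\gamma}$, where $\iota\in\{1,-1\}$ and $0<\gamma=o(1)$. The differential equation has independent Floquet solutions $e^{\pm\gamma x}U_\pm(x)$ with $U_\pm(x+1)=\iota U_\pm(x)$. They satisfy $QU_\pm(k\theta)=\pm\iota\sinh\gamma\;U_\pm(k\theta)$. Therefore
$$\tilde N\,U_\pm(k\theta)=\exp\big(\pm a(\gamma+\iota\phi\sinh\gamma)\big)\,U_\pm(k\theta+a).$$
Since $\phi$ is real and $o(1)$, we have $\gamma+\iota\phi\sinh\gamma\ge\gamma/2$. So the cocycle is uniformly hyperbolic, and $E(\tau)\notin\Sigma_{\tilde v}$.

The spectrum is closed, so
$$\Sigma_{\tilde v}\cap E([0,1])=E([\tau_0,1-\tau_0]).$$
This is an isolated band, and it converges to $\{E_0\}$ as $q\to\infty$. This proves Proposition 6 and Theorem 1. ∎

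## 6. Proofs of the corollaries

*Proof of Corollary 2.* For $0<|\lambda|<1$, the spectrum of $v_\lambda$ has measure $4-4|\lambda|$ [JK]. On the spectrum, $L(E,y)=\max\{0,\log|\lambda|+2\pi|y|\}$ [BJ, A1].

If $|\lambda|e^{2\pi h}<1$, Theorem 1 applies with $h_*=-\frac1{2\pi}\log|\lambda|$. If $|\lambda|e^{2\pi h}=1$, then $v_\lambda$ is a $C^\omega_h$-limit of potentials $v_{\lambda'}$ with $|\lambda'|<|\lambda|$, and the previous case applies to each of them. In both cases, $v_\lambda$ is a limit of potentials with an isolated band.

If $|\lambda|e^{2\pi h}>1$, robustness is the theorem of [GJY1] quoted in §1. ∎

*Proof of Corollary 3.* We use two results of Avila.

- The acceleration (the right derivative of $L(E,\cdot)/2\pi$) is integer valued and upper semicontinuous. A cocycle with $L(E,0)>0$ and zero acceleration at $y=0$ is uniformly hyperbolic [A1].
- The spectrum is absolutely continuous in the subcritical regime [A2]. In particular, every neighbourhood of a subcritical energy meets $\Sigma_v$ in a set of positive measure.

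(a) Choose $h<h_*<h'$ and $E_0\in\Sigma_v$ with $v\in C^\omega_{h'}$ and $L(E_0,y)=0$ for $|y|<h'$. For $E$ near $E_0$, the acceleration at $y=h_*$ vanishes. So the even convex function $L(E,\cdot)$ is constant on $[-h_*,h_*]$. If also $E\in\Sigma_v$, this constant is zero by (F4). These energies form a set of positive measure, and Theorem 1 applies.

(b) If $L(E,0)=0$ for some $E\in\Sigma_v$, then $E$ is subcritical. So $h_c(v)>0$, and (a) applies.

Conversely, positivity of $L(\cdot,0)$ on the spectrum is an open condition in each $C^\omega_h$, by continuity of the spectrum and of the Lyapunov exponent [BJ, AJS]. It implies Cantor spectrum by [GJY2, Theorem 1.1]. ∎

**What remains open.** Suppose $h>h_c(v)$ and $v$ has zero-exponent energies that are not of Type I. Our results do not decide whether Cantor spectrum is $h$-robust at $v$. In particular, they do not decide whether every nonconstant trigonometric polynomial has Cantor spectrum.

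## References

[A1] A. Avila, Global theory of one-frequency Schrödinger operators, *Acta Math.* 215 (2015).

[A2] A. Avila, Almost reducibility and absolute continuity I, arXiv:1006.0704; KAM, Lyapunov exponents, and the spectral dichotomy for typical one-frequency Schrödinger operators, arXiv:2308.11071.

[ABD] A. Avila, J. Bochi, D. Damanik, Cantor spectrum for Schrödinger operators with potentials arising from generalized skew-shifts, *Duke Math. J.* 146 (2009).

[AFK] A. Avila, B. Fayad, R. Krikorian, A KAM scheme for SL(2,ℝ) cocycles with Liouvillean frequencies, *Geom. Funct. Anal.* 21 (2011); arXiv:1001.2878.

[AJ1] A. Avila, S. Jitomirskaya, The Ten Martini Problem, *Ann. of Math.* 170 (2009).

[AJ2] A. Avila, S. Jitomirskaya, Almost localization and almost reducibility, *J. Eur. Math. Soc.* 12 (2010).

[AJS] A. Avila, S. Jitomirskaya, C. Sadel, Complex one-frequency cocycles, *J. Eur. Math. Soc.* 16 (2014).

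[BJ] J. Bourgain, S. Jitomirskaya, Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential, *J. Stat. Phys.* 108 (2002).

[F] A. Furman, On the multiplicative ergodic theorem for uniquely ergodic systems, *Ann. Inst. H. Poincaré Probab. Statist.* 33 (1997).

[GJY1] L. Ge, S. Jitomirskaya, J. You, The Robust Ten Martini Problem, arXiv:2609.15812.

[GJY2] L. Ge, S. Jitomirskaya, J. You, The Supercritical Ten Martini Problem, arXiv:2611.13068.

[GS] M. Goldstein, W. Schlag, On resonances and the formation of gaps in the spectrum of quasi-periodic Schrödinger equations, *Ann. of Math.* 173 (2011).

[HSY] R. Han, W. Schlag, F. Yang, Cantor spectrum at a fixed Diophantine frequency, arXiv:2611.31904.

[HY] X. Hou, J. You, Almost reducibility and non-perturbative reducibility of quasi-periodic linear systems, *Invent. Math.* 190 (2012).

[JK] S. Jitomirskaya, I. Krasovsky, Continuity of the measure of the spectrum for discrete quasiperiodic operators, *Math. Res. Lett.* 9 (2002).

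[J] R. Johnson, Exponential dichotomy, rotation number, and linear differential operators with bounded coefficients, *J. Differential Equations* 61 (1986).

[LY] W. Liu, X. Yuan, Spectral gaps of almost Mathieu operator in exponential regime, arXiv:1311.0658.

[MP] J. Moser, J. Pöschel, An extension of a result by Dinaburg and Sinai on quasi-periodic potentials, *Comment. Math. Helv.* 59 (1984).

[P] J. Puig, Cantor spectrum for the almost Mathieu operator, *Comm. Math. Phys.* 244 (2004).
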